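\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{hyp}{Low-Degree Triangle Hypothesis}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\LL}{\mathcal L}

\title{Approximate Distance Oracles with Almost-Linear Preprocessing\\ Need Almost-Linear Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Can an undirected graph with $m$ edges be preprocessed in $m^{1+o(1)}$ time so that distances can then be approximated within a constant factor polynomially faster than by searching the graph? We show that it cannot, assuming that triangle detection in $n$-vertex graphs of maximum degree $n^\delta$ needs $n^{1+2\delta-o(1)}$ time for some $\delta>0$. For all constants $\alpha\geq2$ and $\eps>0$, an oracle with stretch $\alpha$ and query time $O(m^{1-\eps})$ needs preprocessing time $m^{1+\Omega(\eps/(\alpha^2\log\alpha))}$. This holds for unweighted graphs of maximum degree three, and even if there are only $m^\eps$ queries, all known in advance. Earlier lower bounds applied only to query time $m^{O(1/\alpha)}$. We also show, unconditionally, that slow queries help by more than a constant factor: for every fixed $\eps>0$, preprocessing time $\Ot(mn^{1/k})$ and query time $\Ot(n^\eps)$ suffice for stretch $O(k/\log k)$. Previous oracles with this preprocessing time have stretch $\Omega(k)$.
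\end{abstract}
\newpage

\section{Introduction}\label{sec:Intro}
One distance in a graph with $n$ vertices and $m$ edges can be found in near-linear time by Dijkstra's algorithm. When many distances are wanted, it is natural to preprocess the graph once and answer each query from the resulting data structure, which is called a \emph{distance oracle}. For a very large graph, the preprocessing should take little more time than reading the input. In return we may accept approximate answers, and queries that are merely faster than a search of the whole graph. This paper asks whether even this modest goal can be met.

\subsection{Approximate distances}
An estimate of a distance $d$ has \emph{stretch} $\alpha$ if it lies between $d$ and $\alpha d$. For undirected graphs, Thorup and Zwick~\cite{TZ} gave an oracle with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$, built in $O(kmn^{1/k})$ time. Wulff-Nilsen~\cite{WN} obtained the same oracle parameters in $O(\sqrt km+kn^{1+c/\sqrt k})$ time for a constant $c$, and Kadria and Roditty~\cite{KR} reduced $c$. For constant $k$, Wulff-Nilsen's construction takes linear time unless the graph is sparse. He asked whether linear time can be reached on sparser graphs as well.

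For very fast queries there are conditional negative answers. Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ} showed that stretch $\alpha$ requires preprocessing time $m^{1+\Omega(1/\alpha)}$. The constant in the exponent was improved by Abboud, Bringmann and Fischer~\cite{ABF} and by Jin and Xu~\cite{JX}. All three results require the query time to be $m^{O(1/\alpha)}$. They leave open, for example, a linear-time oracle with stretch $1000$ and query time $\sqrt m$.

There was good reason to hope for such an oracle, because the corresponding tradeoff does exist for space. On sparse graphs, linear space suffices for constant stretch and truly sublinear query time~\cite{AGH}. Slower queries also improve the stretch. Chechik, Lifshitz, Kadria and Roditty~\cite{CLKR} recently obtained stretch $\frac65k+O(1)$ with preprocessing time $\Ot(mn^{1/k})$ and query time $\Ot(n^{1/k})$.

\subsection{Contributions of this paper}
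Our main result (Theorem~\ref{Thm:Lower}) is a conditional negative answer to Wulff-Nilsen's question for \emph{every} constant stretch and \emph{every} truly sublinear query time. With stretch $\alpha$ and query time $O(m^{1-\eps})$, preprocessing must take
\[
  m^{1+\Omega(\eps/(\alpha^2\log\alpha))}
\]
time, even on unweighted graphs of maximum degree three. Thus almost-linear preprocessing forces query time $m^{1-o(1)}$, which breadth-first search achieves with no preprocessing at all. The bound holds already for $m^\eps$ vertex pairs given in advance.

The assumption is that, for at least one $\delta>0$, triangles in graphs of maximum degree $n^\delta$ cannot be detected polynomially faster than by enumerating all two-edge paths. The case $\delta=1/2$ is the hypothesis used in~\cite{ABKZ} for cycle detection. Put as an algorithm, our result says that an oracle with constant stretch, almost-linear preprocessing and truly sublinear queries would beat this enumeration for all $0<\delta\leq1/2$ at once.

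Our second result (Theorem~\ref{Thm:Upper}) is an oracle of size $O(m)$ with preprocessing time $\Ot(mn^{1/k})$, query time $\Ot(n^\eps)$ and stretch $O(k/\log k)$, for any fixed $\eps>0$. To our knowledge, it is the first oracle with this preprocessing time, truly sublinear queries and stretch $o(k)$. Its constants are large, so it improves on~\cite{CLKR} only for large $k$. It shows that the exponent $\Omega(1/\alpha)$ known for fast queries is false for slow ones. The two theorems do not match: for query time $m^q$ with fixed $0<q<1$, they place the best stretch for preprocessing time $m^{1+1/k}$ between $\Omega(\sqrt{k/\log k})$ and $O(k/\log k)$. Table~\ref{tab:Oracles} compares them with earlier results.

The earlier reductions ask one query for each edge that might lie in a triangle. We must detect a triangle with far fewer queries than there are edges. To do so, we give every vertex a random direction in a torus of logarithmic dimension. We then build a graph whose paths are walks in the input that move a point through the torus as they go. A walk that circles a triangle many times pushes the point in the same direction on every lap, and carries it to the antipode. In a triangle-free graph a walk keeps meeting new vertices, so the point moves like a random walk and stays much closer to where it started. It then suffices to ask one query for each cell of a coarse grid on the torus.

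\begin{table}
\caption{Stretch, query time and preprocessing time in undirected graphs. Here $\eps>0$ is a fixed constant. The last two rows are conditional lower bounds on preprocessing time in sparse graphs.}\label{tab:Oracles}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
Stretch & Query time & Preprocessing time & Reference\\
\hline
$2k-1$ & $O(k)$ & $O(kmn^{1/k})$ & \cite{TZ}\\
$2k-1$ & $O(k)$ & $O(\sqrt km+kn^{1+c/\sqrt k})$ & \cite{WN}\\
$\frac65k+O(1)$ & $\Ot(n^{1/k})$ & $\Ot(mn^{1/k})$ & \cite{CLKR}\\
$O(k/\log k)$ & $\Ot(n^\eps)$ & $\Ot(mn^{1/k})$ & this paper\\
\hline
$\alpha$ & $m^{O(1/\alpha)}$ & at least $m^{1+\Omega(1/\alpha)}$ & \cite{ABKZ,ABF,JX}\\
$\alpha$ & $O(m^{1-\eps})$ & at least $m^{1+\Omega(\eps/(\alpha^2\log\alpha))}$ & this paper\\
\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Related work}
The lower bounds of~\cite{ABKZ,ABF,JX} were stated under the 3SUM or APSP hypothesis. Alman and Vassilevska Williams~\cite{AVW} have since refuted both. The reduction in~\cite{ABKZ} passes through a triangle problem in graphs of degree $\sqrt n$, so it remains valid under the case $\delta=1/2$ of our assumption. The algorithm of~\cite{AVW} is for lopsided tripartite graphs, in which one part is very small and its vertices have high degree. We know of no polynomial improvement for the low-degree problem. Pant and Williams~\cite{PW} save logarithmic factors, and the algorithm of Alon, Yuster and Zwick~\cite{AYZ} gives no saving in this range even with optimal matrix multiplication.

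Space lower bounds for sparse graphs are known for very small query time~\cite{SVY,PRT}. For $t$ pairs given in advance, the source-restricted oracle of Roditty, Thorup and Zwick~\cite{RTZ} gives stretch $2k-1$ in $\Ot(mt^{1/k}+t)$ time, and~\cite{CLKR} improves the leading constant of the stretch.

We use several known ideas. Lemmas~\ref{Lem:Piece} and~\ref{Lem:Clean} adapt the dense-piece removal and random slicing of~\cite{ABKZ} to arbitrary degree bounds; we include their proofs. Letting the intended paths follow straight lines in a lattice recalls Hesse's construction~\cite{Hesse}, and attaching terminals by long paths is familiar from lower bounds for $0$-extension~\cite{FHRT}. In our oracle, the logarithm is saved by choosing among many radii, as in the $0$-extension algorithm of Fakcharoenphol, Harrelson, Rao and Talwar~\cite{FHRT}. Running a Thorup--Zwick oracle on a spanner follows~\cite{WN}, and searching a ball at query time follows~\cite{AGH}.

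Section~\ref{sec:Prelim} states the hypothesis and collects our tools. Section~\ref{sec:Oracle} presents the oracle. Section~\ref{sec:Lower}, which can be read independently of it, proves the lower bound. Section~\ref{sec:Concl} lists some open problems.

\section{Definitions, Notation, and Toolbox}\label{sec:Prelim}
All graphs are simple and undirected. We write $d_G$ for distance in $G$, and $\Ot$ hides polylogarithmic factors. In the \emph{$t$-pairs problem} we are given a graph and at most $t$ vertex pairs, and must estimate the distance of each pair. We work on a word RAM with logarithmic word size. Our lower bounds apply to randomized algorithms and oracles in which each answer is correct with probability at least $2/3$. Taking medians over logarithmically many independent runs makes all answers correct with high probability, so we assume that this has been done.

Let $G=(V,E)$ be connected with positive edge weights, let $T\subseteq V$ be a set of $t\geq1$ \emph{terminals}, and let $k\geq2$. Put $A_0=T$ and $A_k=\emptyset$. For $0<i<k$, let $A_i$ contain each member of $A_{i-1}$ independently with probability $t^{-1/k}$. Let $p_i(v)$ be a vertex of $A_i$ nearest to $v$, at distance $h_i(v)$, where $h_i(v)=\infty$ if $A_i$ is empty. The \emph{bunch} of $v$ is
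\[
 B(v)=\bigcup_{i=0}^{k-1}\{w\in A_i : d_G(v,w)<h_{i+1}(v)\}.
\]
\begin{Lem}[\cite{TZ,RTZ}]\label{Lem:Bunch}
The bunches have expected total size $O(knt^{1/k})$. All $p_i(v)$, $h_i(v)$ and $B(v)$, with the distances from $v$ to the members of $B(v)$, can be computed in $\Ot(kmt^{1/k})$ expected time.
\end{Lem}

Baswana and Sen~\cite{BS} find a $(2j-1)$-spanner with $O(jn^{1+1/j})$ edges in $O(jm)$ expected time. Building the Thorup--Zwick oracle on this spanner, as in~\cite{WN}, gives the following.
\begin{Lem}\label{Lem:Compose}
For a constant integer $j\geq1$, a weighted graph with $n$ vertices and $m$ edges has an oracle with stretch $(2j-1)^2$, size $O(n^{1+1/j})$ and query time $O(1)$ that can be built in $\Ot(m+n^{1+2/j})$ expected time.
\end{Lem}

The lower bound rests on the following assumption.
\begin{hyp}
There is a constant $0<\delta\leq1/2$ such that, for every $\eta>0$, no randomized algorithm decides in $O(n^{1+2\delta-\eta})$ time whether an $n$-vertex graph of maximum degree at most $n^\delta$ contains a triangle.
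\end{hyp}

We first reduce to inputs in which two vertices have few common neighbors. For $0<\beta<1$, a \emph{$\beta$-instance} is a tripartite graph on $n$ vertices, given with its three parts and a bound $D$ on its maximum degree, such that $n^\beta\leq D\leq n$ and any two distinct vertices have at most $3\ln n$ common neighbors.

\begin{Lem}\label{Lem:Piece}
Let $X$ and $Y$ be sets of at most $D$ vertices each in a graph of maximum degree at most $D$. In $\Ot(D^{2.91})$ time we can decide whether some edge between $X$ and $Y$ lies in a triangle.
\end{Lem}
\begin{proof}
Scan the adjacency lists of $X$ and $Y$ to find, for each vertex $z$ met, its sets $X_z$ and $Y_z$ of neighbors in $X$ and $Y$. Both $\sum_z|X_z|$ and $\sum_z|Y_z|$ are at most $D^2$. For each $z$ with $|X_z|\leq D^{0.91}$, test all pairs in $X_z\times Y_z$ for adjacency. This takes at most $D^{2.91}$ tests in total. The remaining vertices $z$ form a set $Z$ of size at most $D^{1.09}$. We handle them by multiplying the $X\times Z$ and $Z\times Y$ adjacency matrices. This amounts to $O(D^{0.09})$ square products, each taking $O(D^{2.81})$ time~\cite{Strassen}.
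\end{proof}

\begin{Lem}\label{Lem:Clean}
Suppose that the hypothesis holds with exponent $\delta$, and let $\beta=\delta/100$. Then, for every $\eta>0$, no randomized algorithm detects triangles in $\beta$-instances in $O(n^{1-\eta}D^2)$ time.
\end{Lem}
\begin{proof}
Let $G$ have $n$ vertices and maximum degree at most $D=n^\delta$, with $n$ large. Put $\Lambda=D^{1/50}$ and $K=\lceil D/\Lambda\rceil$.

We process the vertices one at a time, sometimes deleting edges. To process $x$, sample each of its current neighbors with probability $100\ln n/K$. Let $M(x)$ be the set of vertices $y\neq x$ adjacent to at least $50\ln n$ sampled vertices. This takes $\Ot(\Lambda D)$ expected time. By Chernoff bounds, with high probability $M(x)$ contains every $y\neq x$ that has at least $K$ common neighbors with $x$, and no $y$ that has fewer than $K/4$. If a member of $M(x)$ is adjacent to $x$, there is a triangle and we stop.

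If $|M(x)|>K/100$, let $X$ be the neighborhood of $x$, and let $Y$ consist of $x$ and $\lceil K/100\rceil$ members of $M(x)$. Apply Lemma~\ref{Lem:Piece}. If it finds no triangle, delete all edges between $X$ and $Y$ and reset $M(x)$ to $\emptyset$. This isolates $x$ and deletes at least $K^2/800$ edges. Hence it happens $O(nD/K^2)=O(n\Lambda^2/D)$ times, at a total cost of $\Ot(n\Lambda^2D^{1.91})=\Ot(nD^{1.95})$.

No triangle has been destroyed. Each $M(x)$ now has size at most $K/100$ and contains no neighbor of $x$. Every $y\notin M(x)\cup\{x\}$ has fewer than $K$ common neighbors with $x$.

Next color the vertices independently and uniformly with $K$ colors. For each set $C$ of three colors, form a tripartite graph $G_C$. Its vertices are those $x$ whose color is in $C$ and for which no member of $M(x)$ has a color in $C$. Its edges are the edges of $G$ between such vertices of different colors. Let $G'$ be the disjoint union of the graphs $G_C$, padded with isolated vertices to have $n'=nK^2$ vertices. It is built in $\Ot(nK^2+nDK)=\Ot(nD^{1.98})$ time.

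Every triangle of $G'$ comes from one of $G$. Conversely, a triangle of $G$ survives if its vertices get three distinct colors and none of these colors appears in their sets $M(\cdot)$. These sets contain no vertex of the triangle, so the probability of failure is at most $3/K+(3K/100)(3/K)<0.1$.

With high probability, each vertex has at most $2\Lambda$ neighbors of any one color, so $G'$ has maximum degree at most $D'=4\Lambda$. Two distinct vertices $x,y$ of the same $G_C$ satisfy $y\notin M(x)$, so they have fewer than $K$ common neighbors in $G$. With high probability, at most $\ln n$ of these have any one color. Since $n\leq n'\leq n^2$, we have $(n')^\beta\leq D'\leq n'$, and $G'$ is a $\beta$-instance. Finally, $n'(D')^2=O(nD^2)$. An algorithm as in the statement would therefore detect a triangle in $G$ in $\Ot(nD^{1.98}+n^{1-\eta}D^2)$ time, contrary to the hypothesis.
\end{proof}

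\section{An $O(k/\log k)$-Approximate Distance Oracle}\label{sec:Oracle}
Let $G$ be connected with positive edge weights, let $2\leq k\leq\log n$, and let $0<\eps<1$ be a constant. The Thorup--Zwick query joins two vertices through a single member of a bunch. We instead turn the bunches into a graph on a small set of terminals, and allow paths with many edges in that graph.

\subsection{Preprocessing}
Put each vertex in $T$ independently with probability $n^{-\eps/2}$. With high probability, $1\leq t=|T|=O(n^{1-\eps/2})$, and every ball $\{v : d_G(u,v)<h_0(u)\}$ has $O(n^{\eps/2}\log n)$ vertices. Apply Lemma~\ref{Lem:Bunch} and form a graph $H$ on $T$ with two kinds of edges:
\begin{itemize}
\item for each $v\in V$ and $w\in B(v)$, an edge from $p_0(v)$ to $w$ of weight $h_0(v)+d_G(v,w)$;
\item for each edge $uv$ of $G$, of weight $\ell$, an edge from $p_0(u)$ to $p_0(v)$ of weight $h_0(u)+\ell+h_0(v)$.
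\end{itemize}
Discard loops and keep only the lightest of parallel edges. Build the oracle of Lemma~\ref{Lem:Compose} for $H$ with $j=\lceil8/\eps\rceil$. We store this oracle, the values $p_0(v)$ and $h_0(v)$, and the adjacency lists of $G$ sorted by weight.

\subsection{Answering a distance query}
Given $u\neq v$, run Dijkstra's algorithm from $u$, exploring only distances less than $h_0(u)$. If $v$ is reached, return the exact distance. Otherwise return $h_0(u)+\tilde d+h_0(v)$, where $\tilde d$ is the stored oracle's estimate of $d_H(p_0(u),p_0(v))$.

\subsection{Bounding stretch}
The main step holds for an arbitrary terminal set.
\begin{Lem}\label{Lem:Emulator}
For all $a,b\in T$ we have $d_G(a,b)\leq d_H(a,b)\leq(30k/\ln k)\,d_G(a,b)$.
\end{Lem}
\begin{proof}
The weight of each edge of $H$ is the length of a walk in $G$ between its ends, which gives the first inequality. For the second, let $P$ be a shortest path in $G$ from $a$ to $b$, of length $d>0$. Put $S=2k/\ln k$. Every vertex $v$ of $P$ has $h_0(v)\leq d$.

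Fix $v$ on $P$ and let $r_i=h_i(v)+d$. Since $r_k=\infty$, there is a least $i$ with $r_{i+1}>(1+1/S)r_i$. Write $r=r_i$ and $\rho=r/(2S)$. Then
\[
 d\leq r\leq2d(1+1/S)^k\leq2\sqrt k\,d
 \qquad\text{and}\qquad h_{i+1}(v)>h_i(v)+2\rho .
\]
If $u$ is on $P$ and $d_G(u,v)\leq\rho$, then
\[
 d_G(u,p_i(v))\leq h_i(v)+\rho<h_{i+1}(v)-\rho\leq h_{i+1}(u),
\]
so $p_i(v)\in B(u)$. This applies to $u=v$ too. Going through $p_i(v)$, we get
\[
 d_H(p_0(v),p_0(u))\leq2d+2h_i(v)+\rho\leq3r.
\]

Now traverse $P$ in phases, starting with $v=a$. In a phase, move from $v$ to the last vertex $u$ of $P$ with $d_G(u,v)\leq\rho$. If $u=b$, stop. Otherwise cross the next edge of $P$, which costs at most $3d\leq3r$ in $H$, and begin a new phase. A phase other than the last advances by more than its $\rho$ along $P$ and costs at most $6r=12S\rho$. The last phase costs at most $3r\leq6\sqrt k\,d$. As $p_0(a)=a$ and $p_0(b)=b$, we obtain $d_H(a,b)\leq(12S+6\sqrt k)d\leq(30k/\ln k)d$.
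\end{proof}

If the search from $u$ does not reach $v$, then $h_0(u)\leq d_G(u,v)$. Hence $h_0(v)\leq2d_G(u,v)$ and $d_G(p_0(u),p_0(v))\leq4d_G(u,v)$. The returned value is at least $d_G(u,v)$, and its stretch is at most $3+4(2j-1)^2\cdot30k/\ln k$.

\subsection{Running time}
Building $H$ takes $\Ot(mt^{1/k})$ expected time, which also bounds its expected number of edges. The additional term in Lemma~\ref{Lem:Compose} is $t^{1+2/j}\leq t^{1+\eps/4}=O(n)$. During a query we scan each sorted adjacency list only until the tentative distance reaches $h_0(u)$. All scanned edges except the last one of each list lie within the ball, so the search takes $\Ot(n^\eps)$ time.

If instead at most $n^{1-\eps}$ pairs are given in advance, we let $T$ consist of their endpoints and need no search. We have proved the following.

\begin{theorem}\label{Thm:Upper}
Let $0<\eps<1$ be a constant and let $2\leq k\leq\log n$. For a connected undirected graph with positive edge weights, an oracle with stretch $O(k/(\eps^2\log k))$ can be built in $\Ot(mn^{1/k})$ expected time. With high probability it has size $O(m)$ and query time $\Ot(n^\eps)$. For $t\leq n^{1-\eps}$, the $t$-pairs problem can be solved with the same stretch in $\Ot(mt^{1/k})$ expected time.
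\end{theorem}

\section{No Almost-Linear Time Oracle}\label{sec:Lower}
Let $G$ be a $\beta$-instance with $n$ vertices, degree bound $D$ and parts $V_0,V_1,V_2$. Indices of parts are taken modulo $3$. We construct a graph with polynomially fewer than $nD^2$ edges, together with a short list of vertex pairs. If $G$ has a triangle, one of the pairs will be close. If not, all pairs will be farther apart by a prescribed factor $\gamma$.

\paragraph{Parameters:}
Put $b=\lceil6/\beta\rceil$ and $\mu=8b^4+3$. Choose $0<\tau_0\leq1$, depending only on $\beta$, so that
\[
 \tau\bigl(3+\ln(289\mu/\tau)\bigr)\leq\beta/4\qquad\text{for all }0<\tau\leq\tau_0.
\]
Fix an integer $\gamma\geq2$ and a real $0<\tau\leq\tau_0$, and define
\[
 s=\left\lceil\frac{288\,\gamma\mu\ln(8\gamma)}{\tau}\right\rceil,\qquad R=4\gamma s,\qquad
 N=\left\lfloor\frac{\tau\ln n}{\ln(8\gamma)}\right\rfloor,\qquad \Delta=n^{1/(3R)}.
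\]
Until the statement of Lemma~\ref{Lem:Reduction}, $n$ is large and hidden constants may depend on $\beta$, $\gamma$ and $\tau$. In particular, $R$ is a constant. We have
\begin{equation}\label{eq:N}
 (8\gamma)^N\leq n^\tau\qquad\text{and}\qquad sN\geq144\,\gamma\mu\ln n.
\end{equation}

Let $\mathbb T=(\mathbb Z/2R\mathbb Z)^N$. The distance between two points of this torus is the sum of their cyclic distances in the $N$ coordinates. The \emph{antipode} of $p$ is $\bar p=p+(R,\ldots,R)$, at distance $RN$ from $p$. Since $s\leq(8\gamma)^2\cdot289\mu/\tau$, the choice of $\tau_0$ gives
\[
 |\mathbb T|=(8\gamma s)^N\leq n^{\tau(1+\ln s/\ln(8\gamma))}\leq n^{\beta/4}.
\]
Also $\Delta\leq n^{\beta/4}$, because $R\geq b$. Let $J=\lceil D/(\Delta|\mathbb T|)\rceil$. A \emph{label} is an element of $\mathbb T\times\{1,\ldots,J\}$, and the number of labels is $W=J|\mathbb T|$. Thus
\begin{equation}\label{eq:W}
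 J\geq n^{\beta/2}\qquad\text{and}\qquad D/\Delta\leq W\leq2D/\Delta\leq n.
\end{equation}

\paragraph{The layered graph:}
Each vertex $x$ of $G$ receives an \emph{origin} $o(x)\in\mathbb T$, a \emph{direction} $\sigma(x)\in\{-1,1\}^N$, and values $g_i(x)\in\{1,\ldots,J\}$ for $-3\leq i\leq3R$. All these choices are uniform and independent. Define the labels
\[
 \lambda_i(x)=\bigl(o(x)+\lfloor i/3\rfloor\,\sigma(x),\ g_i(x)\bigr).
\]

The graph $\LL$ has layers $0,\ldots,3R$. We call its vertices \emph{nodes}, to distinguish them from those of $G$. A node in layer $i$ consists of a vertex $x\in V_i$ and four labels $a_{i-3},a_{i-2},a_{i-1},a_i$ such that
\[
 a_{i-3}=\lambda_{i-3}(x)\qquad\text{and}\qquad a_i=\lambda_i(x).
\]
The two \emph{inner} labels $a_{i-2}$ and $a_{i-1}$ are arbitrary. A node in layer $i$ and a node in layer $i+1$ are adjacent if their vertices are adjacent in $G$ and they agree on $a_{i-2},a_{i-1},a_i$.

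Consider a node in layer $i$ and a neighbor $y$ of its vertex. If $y\in V_{i+1}$ and $i<3R$, we can step to a node with vertex $y$ exactly when $\lambda_{i-2}(y)=a_{i-2}$. If $y\in V_{i-1}$ and $i>0$, we can do so exactly when $\lambda_{i-1}(y)=a_{i-1}$. In both cases the node reached is unique.

An edge of $G$ gives $W$ edges between each relevant pair of consecutive layers, one for each value of the shared label that neither vertex determines. So $\LL$ has $O(nW^2)$ nodes and $O(nDW)$ edges. By~(\ref{eq:W}) both numbers are $O(nD^2/\Delta)$, and $\LL$ can be built in $\Ot(nD^2/\Delta)$ time.

The \emph{position} of a node in layer $i$ is the torus component of its label $a_{3\lfloor i/3\rfloor}$. The two ends of an edge have the same position unless they lie in layers $3r-1$ and $3r$ for some $r$. In that case, if $y$ is the vertex of the node in layer $3r$, their positions are
\begin{equation}\label{eq:move}
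 o(y)+(r-1)\sigma(y)\qquad\text{and}\qquad o(y)+r\sigma(y),
\end{equation}
respectively.

\begin{Lem}\label{Lem:Yes}
If $G$ has a triangle, then $\LL$ has a path with $3R$ edges from layer $0$ to layer $3R$ whose ends have antipodal positions.
\end{Lem}
\begin{proof}
Let the triangle have vertices $x_i\in V_i$, with indices extended periodically. Put $a_i=\lambda_i(x_i)$ for $-3\leq i\leq3R$. Since $x_{i-3}=x_i$, the vertex $x_i$ and the labels $a_{i-3},\ldots,a_i$ form a node in layer $i$. Consecutive nodes are adjacent. The end positions differ by $R\sigma(x_0)$, which equals $(R,\ldots,R)$ modulo $2R$.
\end{proof}

\paragraph{Counting paths:}
We now show that without a triangle no path of this length travels far. Paths are always simple. A \emph{plan} consists of a starting layer $i$, two inner labels, and a walk $x_0,\ldots,x_\ell$ in $G$ with $x_0\in V_i$ and $\ell\leq3R$. The plan is \emph{realized} if $\LL$ has a walk through nodes with these vertices that starts at the node given by $i$, $x_0$ and the two inner labels. Such a walk is unique, since the parts of the vertices determine the layers. Every path of $\LL$ with at most $3R$ edges realizes a plan.

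An index $j\geq1$ of a plan is \emph{new} if $x_j$ does not occur earlier in the walk. It is \emph{special} if it is new and $x_j$ is adjacent in $G$ to one of the earlier vertices other than $x_{j-1}$. The \emph{weight} of a plan with $\nu$ new indices is $W^{-\nu}$.

\begin{Lem}\label{Lem:Plans}
Conditioned on any values of all the directions, the probability that a plan is realized is at most its weight. For each constant $f\geq0$, the plans with at least $f$ special indices have total weight $O(n^4(3\ln n/D)^f)$.
\end{Lem}
\begin{proof}
Fix the directions. Reveal the origin and the values $g_i$ of each vertex when it first occurs in the walk. Let $j$ be a new index. If the walk exists up to index $j-1$, its current node is determined by the plan and the values revealed so far. The next step requires a particular label of $x_j$ to equal a label of this node. The label of $x_j$ is uniform, because its origin and its values $g_i$ have not been revealed. So the step succeeds with probability at most $1/W$. This proves the first claim.

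For the second, there are $O(nW^2)=O(n^3)$ choices of the starting layer, the inner labels and $x_0$. There are $O(1)$ ways to specify the length of the walk, which indices are new, and which earlier vertex each other index repeats. There are also $O(1)$ ways to mark $f$ special indices and, for each, the earlier index that makes it special. At a marked index, $x_j$ is a common neighbor of two distinct vertices already chosen, so it has at most $3\ln n$ choices. At any other new index it has at most $D$ choices. The total weight is therefore
\[
 O\Bigl(n^3\max_{0\leq\nu\leq3R}(D/W)^\nu\,(3\ln n/D)^f\Bigr).
\]
By~(\ref{eq:W}), $(D/W)^\nu\leq\Delta^{3R}=n$.
\end{proof}

Call an integer vector $(c_y)$, indexed by the vertices of a plan, \emph{admissible} if $|c_y|\leq\mu$ for all $y$ and $\sum_y|c_y|\leq3R$.

\begin{Lem}\label{Lem:Good}
With probability $1-O(1/n)$, all of the following hold.
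\begin{enumerate}
\item[(i)] Every realized plan has fewer than $b$ special indices.
\item[(ii)] For all distinct vertices $y,y'$, there are fewer than $b$ indices $i$ with $g_i(y)=g_i(y')$.
\item[(iii)] For every realized plan and every admissible vector, $\|\sum_yc_y\sigma(y)\|_1<sN$.
\end{enumerate}
\end{Lem}
\begin{proof}
Since $D^b\geq n^6$, Lemma~\ref{Lem:Plans} shows that (i) fails with probability $\Ot(n^{-2})$. Since $J^b\geq n^3$, (ii) fails with probability $O(n^2J^{-b})=O(1/n)$.

For (iii), fix a plan, an admissible vector and a sign vector $\xi\in\{-1,1\}^N$. The inner product $\langle\xi,\sum_yc_y\sigma(y)\rangle$ is a sum of independent random signs whose squared coefficients add up to $N\sum_yc_y^2\leq3\mu RN$. By Hoeffding's inequality and~(\ref{eq:N}), it is at least $sN$ with probability at most
\[
 \exp\Bigl(-\frac{s^2N^2}{6\mu RN}\Bigr)=\exp\Bigl(-\frac{sN}{24\gamma\mu}\Bigr)\leq n^{-6}.
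\]
The $\ell_1$ norm is the maximum of this inner product over the $2^N\leq n$ choices of $\xi$, and a plan has $O(1)$ admissible vectors. So the probability that some admissible vector for the plan violates the inequality is $O(n^{-5})$. This event depends only on the directions. By Lemma~\ref{Lem:Plans}, the probability that it occurs and the plan is realized is $O(n^{-5})$ times the weight of the plan. All plans together have weight $O(n^4)$.
\end{proof}

\paragraph{Bounding displacement:}
The next lemma is the only place where the absence of triangles is used.

\begin{Lem}\label{Lem:Layers}
Suppose that $G$ is triangle-free and that (i) and (ii) hold. On a path $P$ of $\LL$ with at most $3R$ edges, each vertex of $G$ occurs in at most $\mu$ different layers.
\end{Lem}
\begin{proof}
First note that the vertices $x_0,x_1,\ldots$ along $P$ satisfy $x_{j-1}\neq x_{j+1}$. Otherwise the corresponding nodes would both be the unique neighbor of the $j$th node with that vertex, and $P$ would not be simple.

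Call $y$ a \emph{successor} of $x$ if $y$ immediately follows some occurrence of $x$ on $P$. We claim that each $x$ has fewer than $2b$ successors. To prove this, consider the suffix of $P$ that starts at the first occurrence of $x$, and write its vertices as $x=x_0,\ldots,x_\ell$. By (i), its plan has at most $b-1$ special indices. Let $j$ be the first index at which a successor $y$ occurs in the suffix.
\begin{itemize}
\item If $x_{j-1}\neq x$, then $j$ is special, because $y$ is adjacent to $x_0$. At most $b-1$ successors are of this kind.
\item If $x_{j-1}=x$, then $j$ begins a maximal run $j,\ldots,j'$ of new indices. Different successors give different runs. If $j'<\ell$, then $x_{j'+1}$ is an earlier vertex that is adjacent to $x_{j'}$ and different from $x_{j'-1}$, so $j'$ is special. At most $b$ successors are of this kind.
\end{itemize}
This proves the claim.

Now consider four consecutive nodes of $P$, the first of them in layer $i$. We claim that there are distinct vertices $y,y'$ and an integer $e$, all determined by the sequence of the four vertices, such that $g_{i+e}(y)=g_{i+e}(y')$. The sequence determines which of the three steps go up a layer and which go down.

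If the steps do not all go the same way, then two nodes in some layer $i'$ are joined through a node in an adjacent layer. Their vertices $y$ and $y'$ are distinct, as noted above. If the middle node is in layer $i'+1$, all three nodes share $a_{i'}$, so $\lambda_{i'}(y)=\lambda_{i'}(y')$. If it is in layer $i'-1$, they share $a_{i'-3}$, so $\lambda_{i'-3}(y)=\lambda_{i'-3}(y')$.

If the steps all go the same way, the four nodes lie in layers $i',\ldots,i'+3$ for some $i'$, and they all share $a_{i'}$. The vertices $y$ and $y'$ of the lowest and highest node thus satisfy $\lambda_{i'}(y)=\lambda_{i'}(y')$. They are distinct because $G$ has no triangle. This proves the second claim.

By (ii), any given sequence of four vertices therefore starts in fewer than $b$ different layers. By the first claim, fewer than $(2b)^3$ of the sequences on $P$ begin with a given vertex $x$. The last three nodes of $P$ add at most three layers. Hence $x$ occurs in at most $8b^4+3=\mu$ layers.
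\end{proof}

\begin{Lem}\label{Lem:No}
Suppose that $G$ is triangle-free and that (i)--(iii) hold. If $P$ is a path of $\LL$ with at most $3R$ edges, then the positions of its ends are at distance less than $sN$.
\end{Lem}
\begin{proof}
Define an auxiliary multigraph on $\{0,\ldots,R\}\times\mathbb T$. For each $y\in V_0$ and $1\leq r\leq R$, it has an edge $e_{y,r}$ joining
\[
 \bigl(r-1,\ o(y)+(r-1)\sigma(y)\bigr)\qquad\text{and}\qquad\bigl(r,\ o(y)+r\sigma(y)\bigr).
\]
Map a node in layer $i$ with position $p$ to $(\lfloor i/3\rfloor,p)$. By~(\ref{eq:move}), this turns $P$ into a walk with at most $3R$ edges. The walk uses $e_{y,r}$ only if $y$ occurs on $P$ in layer $3r$. Erase closed subwalks until no edge is used twice. The ends are unchanged, and traversing $e_{y,r}$ changes the position by $\pm\sigma(y)$. So the end positions differ by $\sum_yc_y\sigma(y)$ modulo $2R$, where $\sum_y|c_y|\leq3R$ and $|c_y|$ is at most the number of layers in which $y$ occurs on $P$. By Lemma~\ref{Lem:Layers}, $(c_y)$ is admissible. Now apply (iii).
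\end{proof}

\paragraph{The queries:}
Divide $\mathbb T$ into $(8\gamma)^N$ cubic \emph{cells} by cutting each coordinate into $8\gamma$ intervals of $s$ consecutive values. Each cell has diameter less than $sN$. As $s$ divides $R$, the antipodes of the points of a cell $C$ form a cell $\bar C$.

We extend $\LL$ to an unweighted graph $F$. For each cell $C$, add a vertex $v_C$. Join it by a separate path with $3R$ edges to each node in layer $0$ or layer $3R$ whose position is in $C$. To make $F$ connected, also add a root, and join it by a separate path with $9\gamma R$ edges to every node and every $v_C$. The query pairs are $(v_C,v_{\bar C})$, one for each cell.

\begin{Lem}\label{Lem:Reduction}
From a $\beta$-instance $G$ we can construct, in $\Ot(nD^2/\Delta)$ time, a connected unweighted graph $F$ with at least $n$ edges and a list of at most $n^\tau$ vertex pairs with the following properties. If $G$ has a triangle, some pair is at distance at most $9R$. If not, then with probability $1-O(1/n)$ every pair is at distance more than $9\gamma R$.
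\end{Lem}
\begin{proof}
The bounds on time and size follow from the construction and~(\ref{eq:N}). If $G$ has a triangle, extend the path of Lemma~\ref{Lem:Yes} by $3R$ edges at each end to obtain a path of length $9R$ between a query pair.

Now suppose that $G$ is triangle-free and that (i)--(iii) hold. Assume that some path from $v_C$ to $v_{\bar C}$ has length at most $9\gamma R$. It is too short to visit the root. Cut it at the cell vertices into $f\geq1$ segments. The $j$th segment consists of a path in $\LL$, say with $\ell_j$ edges, and $3R$ further edges at each end. Hence $\sum_j(\ell_j+6R)\leq9\gamma R$.

Let $p\in C$ be the position of the first node visited. We travel from $p$ to $\bar p$ in the torus by following the positions along the path. Cut the $j$th path in $\LL$ into at most $\ell_j/(3R)+1$ pieces with at most $3R$ edges each. By Lemma~\ref{Lem:No}, each piece is a move of length less than $sN$. Between consecutive segments we make one move within a cell. After the last segment we make one move within $\bar C$, to $\bar p$. These $f$ moves also have length less than $sN$. The total number of moves is at most
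\[
 \sum_{j=1}^f\Bigl(\frac{\ell_j}{3R}+2\Bigr)\leq3\gamma .
\]
So $p$ and $\bar p$ are at distance less than $3\gamma sN$. But their distance is $RN=4\gamma sN$, a contradiction.
\end{proof}

\paragraph{The lower bound:}
Assume the hypothesis, and let $\beta$ be as in Lemma~\ref{Lem:Clean}. Given constants $\alpha\geq2$ and $0<\eps\leq1$, apply Lemma~\ref{Lem:Reduction} with $\gamma=\lceil3\alpha\rceil$ and $\tau=\tau_0\eps$. Then $R\leq c'\alpha^2\log\alpha/\eps$, where $c'$ depends only on $\delta$.

We first reduce the degree. Let $q=\lceil\log_2|E(F)|\rceil$. Replace each vertex of $F$ by a binary tree of depth at most $q$ with one leaf for each incident edge. Replace each edge by a path with $q$ edges between its two leaves. Each vertex is represented by the root of its tree. The new graph is connected and has maximum degree three, and a distance $d$ in $F$ becomes a distance between $qd$ and $3qd$. Its number of edges $m$ satisfies
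\[
 n\leq m=\Ot(nD^2/\Delta),
\]
so $m\leq n^3$ for large $n$. There are at most $n^\tau\leq m^\eps$ query pairs.

If $G$ has a triangle, some estimate of stretch $\alpha$ is at most $27\alpha qR\leq9\gamma qR$. Otherwise, with high probability, all estimates exceed $9\gamma qR$. Suppose that the estimates can be computed in $O(m^{1+1/(18R)})$ time. Since $m^{1/(18R)}\leq n^{1/(6R)}=\sqrt\Delta$, we can then decide whether $G$ has a triangle in time
\[
 \Ot\bigl(nD^2/\sqrt\Delta\bigr)=\Ot\bigl(n^{1-1/(6R)}D^2\bigr).
\]
This contradicts Lemma~\ref{Lem:Clean}. Finally, an oracle with query time $O(m^{1-\eps})$ answers all $m^\eps$ queries in $O(m)$ time, so the same bound applies to its preprocessing. Taking $c=1/(18c')$ gives our main result.

\begin{theorem}\label{Thm:Lower}
Assume the Low-Degree Triangle Hypothesis. There is a constant $c>0$ such that the following holds for all constants $\alpha\geq2$ and $0<\eps\leq1$, even for connected unweighted graphs with $m$ edges and maximum degree three.
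\begin{enumerate}
\item No algorithm solves the $m^\eps$-pairs problem with stretch $\alpha$ in $O(m^{1+c\eps/(\alpha^2\log\alpha)})$ time.
\item No distance oracle with stretch $\alpha$ has both preprocessing time $O(m^{1+c\eps/(\alpha^2\log\alpha)})$ and query time $O(m^{1-\eps})$.
\end{enumerate}
In particular, no oracle with constant stretch and preprocessing time $m^{1+o(1)}$ has query time $O(m^{1-\eps})$ for any $\eps>0$.
\end{theorem}

The theorem extends directly to other problems. Under the same hypothesis, almost-linear time does not suffice to approximate within a constant factor all distances among $m^\eps$ given vertices. Likewise, no dynamic oracle with constant stretch and truly sublinear queries can process $m$ edge insertions, starting from the empty graph, in $m^{1+o(1)}$ total time.

\section{Concluding Remarks}\label{sec:Concl}
Under the Low-Degree Triangle Hypothesis, almost-linear preprocessing of a sparse graph gives no polynomial advantage over breadth-first search, whatever constant stretch is allowed. The obstacle is time and not space. For any fixed $\zeta>0$, Theorem~\ref{Thm:Upper} gives an oracle of linear size with constant stretch and query time $\Ot(m^\zeta)$ after $\Ot(m^{1+\zeta})$ preprocessing.

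We have not determined the exact dependence on the stretch. For $t=m^\eps$ pairs in a sparse graph, with fixed $0<\eps<1$ and large $\alpha$, our bounds on the running time are
\[
 m\,t^{\Omega(1/(\alpha^2\log\alpha))}\qquad\text{and}\qquad m\,t^{O(1/(\alpha\log\alpha))}.
\]
Is stretch close to $\sqrt k$ achievable in $\Ot(mt^{1/k})$ time? It would also be interesting to base Theorem~\ref{Thm:Lower} on the weaker assumption that triangle detection has no almost-linear time algorithm. Our reduction saves only a small polynomial factor over enumerating two-edge paths, so this seems to need a new idea.

\end{document}
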